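\documentclass{amsart}
\title[Arbitrary Lie algebras of holomorphic vector fields]
{Arbitrary Lie algebras of holomorphic vector fields on deformations of simply connected compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\pd}[1]{\frac{\partial}{\partial #1}}

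\begin{document}

\begin{abstract}
For each $n$ we construct a simply connected compact complex manifold such that every complex Lie algebra of dimension at most $n$ is the Lie algebra of all holomorphic vector fields on arbitrarily small deformations of it.
For this purpose, we show that every connected linear complex Lie group, algebraic or not, is the identity component of the automorphism group of a simply connected compact complex manifold.
\end{abstract}

\maketitle

\section{Introduction}
By a theorem of Bochner and Montgomery \cite{BoM}, the automorphisms of a compact complex manifold $X$ form a complex Lie group, whose Lie algebra is the space $H^{0}(X,TX)$ of holomorphic vector fields.
It is natural to ask which Lie algebras arise in this way, and how they can change when $X$ is deformed.
In the K\"ahler case there are strong restrictions.
Fujiki \cite{Fu} and Lieberman \cite{Li} prove that, for a simply connected compact K\"ahler manifold, the identity component $\Aut^{0}(X)$ is a linear algebraic group.
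Conversely, Brion \cite{Br} proves that every connected complex algebraic group is $\Aut^{0}(X)$ for some projective manifold $X$.

Outside K\"ahler geometry much less is known.
Complex parallelizable manifolds (\cite{Wa}) realize the Lie algebras of complex Lie groups with cocompact lattices, but these Lie algebras are unimodular and these manifolds have infinite fundamental groups.
Winkelmann \cite{Wi} realizes every connected real Lie group as an automorphism group, but on a non-compact manifold.
For simply connected non-K\"ahler compact manifolds, holomorphic vector fields have been computed in particular families (see e.g. \cite{IK, Se}).
To our knowledge, the literature does not decide whether any analogue of the restriction of Fujiki and Lieberman holds for such manifolds.

In this paper we show that there is no restriction at all, even among the small deformations of a single manifold.
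We first prove that every connected linear complex Lie group is $\Aut^{0}(X)$ for a simply connected compact complex manifold $X$, which moreover contains the projective space of any given representation equivariantly (Theorem \ref{real}).
Our main result is that, for each $n$, there is one simply connected compact complex manifold whose arbitrarily small deformations realize \emph{every} complex Lie algebra of dimension at most $n$ as their Lie algebra of holomorphic vector fields (Theorem \ref{univ}).
In particular, all these Lie algebras occur on one smooth manifold.
A bound on the dimension is necessary, since $\dim H^{0}(X,TX)$ is upper semicontinuous.
The same statement holds with any finitely presented group as the fundamental group (Corollary \ref{pi}).

Two ingredients of the proof come from earlier work.
The method of cutting down an automorphism group by equivariant blow-ups, with centers built from an orbit closure, is that of Brion \cite{Br}.
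Applied to projective manifolds, it produces only algebraic groups.
We combine it with a deformation of a Calabi-Eckmann manifold (\cite{CE}) by a nilpotent vector field, which belongs to the families studied by Akao \cite{Aka} and by Loeb and Nicolau \cite{LN}.

In terms of Lie groups, the role of this deformation is the following.
Every connected linear complex Lie group is the identity component of a group of the form
\[\{h\in H\mid \chi_{j}(h)=e^{\lambda_{j}(h)},\ j=1,\dots,r\},
\]
where $H$ is a linear algebraic group and $\chi_{j}:H\to \C^{\ast}$ and $\lambda_{j}:H\to \C$ are algebraic homomorphisms.
Thus the only transcendental object to be realized is the graph of the exponential function.
We show that the deformed Calabi-Eckmann manifold, blown up at two suitable points, has exactly one holomorphic vector field up to scalars, and that its flow acts on an invariant projective plane through $t\mapsto (e^{t},t)\in \C^{\ast}\times \C$.

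The simplest example is given by the Lie algebras
\[\fr_{\alpha}=\langle x,y_{1},y_{2}\rangle,\qquad [x,y_{1}]=y_{1},\quad [x,y_{2}]=\alpha y_{2},\quad [y_{1},y_{2}]=0 \qquad (\alpha\in\C).
\]
For $\alpha\notin \Q$ they do not occur on any simply connected compact K\"ahler manifold.
All of them occur on small deformations of one simply connected compact complex manifold with a $4$-dimensional automorphism group (Examples \ref{ex1} and \ref{ex2}).

\section{Notations and conventions}

Manifolds are connected.
Lie algebras and representations are complex and finite-dimensional, and representations of complex Lie groups are holomorphic.
We write $\PP(V)$ for the space of lines in $V$.
A complex Lie group is called \emph{linear} if it has a faithful representation.
By Ado's theorem, every Lie algebra is the Lie algebra of a connected linear complex Lie group.

Let $X$ be a compact complex manifold.
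We identify the Lie algebra of $\Aut^{0}(X)$ with $H^{0}(X,TX)$.
The sign convention for the bracket plays no role, since a Lie algebra is isomorphic to its opposite.
For a closed analytic subset $Z\subset X$, we denote by $\Aut^{0}(X,Z)$ the identity component of the group of automorphisms preserving $Z$.
It is a closed complex Lie subgroup of $\Aut^{0}(X)$, and it preserves each irreducible component of $Z$.
For compact $X$ and $Y$ we have $H^{0}(X\times Y,T(X\times Y))=H^{0}(X,TX)\oplus H^{0}(Y,TY)$, and hence
\[\Aut^{0}(X\times Y)=\Aut^{0}(X)\times \Aut^{0}(Y).
\]

We use the following standard facts on complex linear algebraic groups (see \cite{Bo}, in particular Sections 5 and 7).
\begin{itemize}
\item[(A1)] Let $G\subset GL(W)$ be a connected complex Lie subgroup, not necessarily closed, with Lie algebra $\g$. Its Zariski closure $H$ is connected, and $[H,H]$ is a connected algebraic subgroup with Lie algebra $[\g,\g]$. In particular $[H,H]\subset G$.
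\item[(A2)] A connected commutative linear algebraic group is isomorphic to $\C^{p}\times T$ for an algebraic torus $T$.
\item[(A3)] Let $\Gamma$ be an algebraic subgroup of a linear algebraic group $L$, with ideal $I\subset \C[L]$. Let $R\subset \C[L]$ be a finite-dimensional subspace which is stable under right translations and contains generators of $I$, and put $k=\dim (I\cap R)$. Then $\Gamma$ is the stabilizer in $L$ of the line $\bigwedge^{k}(I\cap R)\subset \bigwedge^{k}R$.
\end{itemize}

\section{A deformation of a Calabi-Eckmann manifold}
Let $e_{0},e_{1},e_{2}$ and $f_{0},f_{1}$ be the standard bases of $\C^{3}$ and $\C^{2}$, with coordinates $z=(z_{0},z_{1},z_{2})$ and $w=(w_{0},w_{1})$.
Define $N\in \gl_{3}$ by $Ne_{1}=e_{2}$ and $Ne_{0}=Ne_{2}=0$.
We regard a pair $(A,B)\in \gl_{3}\oplus \gl_{2}$ as the linear vector field on $\C^{5}$ whose value at $(z,w)$ is $(Az,Bw)$.
On $\Omega=(\C^{3}-\{0\})\times (\C^{2}-\{0\})$, consider the vector field
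\[\xi_{\epsilon}=(1+\epsilon N,\sqrt{-1})=\sum_{i=0}^{2}z_{i}\pd{z_{i}}+\epsilon z_{1}\pd{z_{2}}+\sqrt{-1}\sum_{j=0}^{1}w_{j}\pd{w_{j}}
\]
for $\vert\epsilon\vert\le 1$.
Its flow is the action of $\C$ given by
\[s\cdot (z,w)=(z(s),w(s))=\left(e^{s}(z_{0},z_{1},z_{2}+\epsilon sz_{1}),\ e^{\sqrt{-1}s}w\right).
\]
Writing $s=x+\sqrt{-1}y$, we have $\log\vert w(s)\vert=\log \vert w\vert-y$ and
\[\pd{x}\vert z(s)\vert^{2}=2\vert z(s)\vert^{2}+2\operatorname{Re}\left(\epsilon z_{1}(s)\overline{z_{2}(s)}\right)\ge \vert z(s)\vert^{2}.
\]
Hence, for each $(z,w)\in\Omega$, there is a unique $s$ with $\vert z(s)\vert=\vert w(s)\vert=1$, and it depends smoothly on $(z,w)$ by the implicit function theorem.
This means that the action map $\C\times S^{5}\times S^{3}\to \Omega$ is a diffeomorphism.
Thus the action is free and proper, and $M_{\epsilon}=\Omega/\C$ is a compact complex manifold of dimension $4$ diffeomorphic to $S^{5}\times S^{3}$.
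This is a case of the transversality construction of \cite{Ha, LN}.
The manifold $M_{0}$ is a Calabi-Eckmann manifold, and rescaling $z_{2}$ shows that all $M_{\epsilon}$ with $\epsilon\neq 0$ are biholomorphic.

We put $\xi=\xi_{1}$ and $M=M_{1}$, and we denote the projection by $q:\Omega\to M$.
The vector fields on $M$ are given by a centralizer, as they are for the non-resonant deformations of compact Lie groups in \cite{IK}.
We give a direct proof.

\begin{prop}\label{vf}
The projection $q$ induces an isomorphism
\[\{(A,B)\in \gl_{3}\oplus\gl_{2}\mid AN=NA\}/\C\xi\cong H^{0}(M,TM).
\]
\end{prop}
\begin{proof}
Give $z_{i}$, $w_{j}$, $\pd{z_{i}}$ and $\pd{w_{j}}$ the bidegrees $(1,0)$, $(0,1)$, $(-1,0)$ and $(0,-1)$ respectively.
The polynomial $k$-vector fields of bidegree $(a,b)$ form a finite-dimensional space $P^{k}_{a,b}$.
We have $P^{0}_{0,0}=\C$ and $P^{1}_{0,0}=\gl_{3}\oplus\gl_{2}$.
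The Lie derivative $L_{\xi}$ acts on $P^{k}_{a,b}$ as the sum of the scalar $a+\sqrt{-1}b$ and a nilpotent operator.
Hence it is invertible unless $(a,b)=(0,0)$.

The five components of $\xi$ form a basis of the linear forms on $\C^{5}$.
Therefore the Koszul complex of polynomial polyvector fields, with differential $\wedge\,\xi$, is exact in degrees less than $5$.
Since $\xi$ has bidegree $(0,0)$, we obtain the exact sequence
\begin{equation}\label{kos}
0\longrightarrow \C\xrightarrow{\wedge\xi} \gl_{3}\oplus\gl_{2}\xrightarrow{\wedge\xi} P^{2}_{0,0}\xrightarrow{\wedge\xi} P^{3}_{0,0}.
\end{equation}
A pair $(A,B)$ with $AN=NA$ commutes with $\xi$, and so it descends to $M$.
By \eqref{kos}, it descends to zero if and only if it is a multiple of $\xi$.

Conversely, let $u\in H^{0}(M,TM)$.
Local lifts $\tilde u$ of $u$ to $\Omega$ are unique modulo $\xi$, and $[\xi,\tilde u]$ is proportional to $\xi$.
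Thus $\beta=\tilde u\wedge \xi$ is a globally defined holomorphic bivector field on $\Omega$, with $L_{\xi}\beta=0$ and $\beta\wedge\xi=0$.
Since $\C^{5}-\Omega$ has codimension $2$, $\beta$ extends to $\C^{5}$.
Each bihomogeneous component of its Taylor series is annihilated by $L_{\xi}$, and so $\beta\in P^{2}_{0,0}$.
By \eqref{kos}, we have $\beta=v\wedge \xi$ for some $v=(A,B)$, and then $v$ is a lift of $u$.
From $[\xi,v]\wedge\xi=L_{\xi}\beta=0$ and \eqref{kos}, we get $[\xi,v]=c\xi$ for a constant $c$.
The $\gl_{2}$-component of $[\xi,v]$ vanishes, because that of $\xi$ is a scalar matrix.
Hence $c=0$ and $AN=NA$.
\end{proof}

Consider the points $p_{0}=q(e_{0},f_{0})$ and $p_{1}=q(e_{1},f_{1})$ of $M$, and the vector field
\[\zeta=z_{1}\pd{z_{1}}+(z_{1}+z_{2})\pd{z_{2}}+\sqrt{-1}w_{1}\pd{w_{1}}.
\]
It commutes with $\xi$, it vanishes at $(e_{0},f_{0})$, and it equals $\xi$ at $(e_{1},f_{1})$.
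Thus it induces a vector field on $M$ vanishing at $p_{0}$ and $p_{1}$.

\begin{prop}\label{two}
Every holomorphic vector field on $M$ vanishing at $p_{0}$ and $p_{1}$ is induced by a constant multiple of $\zeta$.
\end{prop}
\begin{proof}
Represent the vector field by $(A,B)$ as in Proposition \ref{vf}.
By assumption, $(A,B)$ is proportional to $\xi$ at $(e_{0},f_{0})$ and at $(e_{1},f_{1})$.
After subtracting a multiple of $\xi$, we have
\[Ae_{0}=0,\quad Bf_{0}=0,\quad Ae_{1}=c(e_{1}+e_{2}),\quad Bf_{1}=c\sqrt{-1}f_{1}
\]
for some $c\in\C$.
Then $Ae_{2}=ANe_{1}=NAe_{1}=ce_{2}$, and hence $(A,B)=c\zeta$.
\end{proof}

The flow of $\zeta$ is
\[(z,w)\mapsto \left(z_{0},\ e^{t}z_{1},\ e^{t}(z_{2}+tz_{1}),\ w_{0},\ e^{\sqrt{-1}t}w_{1}\right).
\]
It fixes $(e_{0},f_{0})$ and preserves the hyperplane $\{w_{0}=1\}$, which is transverse to $\xi$.
Thus the restrictions of $z_{0}-1,z_{1},z_{2},w_{1}$ to this hyperplane give local coordinates on $M$ at $p_{0}$.
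In the corresponding linear coordinates, the flow acts on $T_{p_{0}}M$ by
\begin{equation}\label{iso}
(u_{0},u_{1},u_{2},u_{3})\mapsto \left(u_{0},\ e^{t}u_{1},\ e^{t}(u_{2}+tu_{1}),\ e^{\sqrt{-1}t}u_{3}\right).
\end{equation}
This representation of $\C$ is faithful, and so we have:

\begin{cor}\label{gad}
The flow of $\zeta$ gives an isomorphism $\C\cong\Aut^{0}(M,\{p_{0},p_{1}\})$, and $t\in\C$ acts on $T_{p_{0}}M$ by \eqref{iso}.
\end{cor}

\begin{rem}
The Jordan block in \eqref{iso} comes from the nilpotent term of $\xi$.
It ties the multiplicative parameter $e^{t}$ to the additive parameter $t$, and this is the reason for using $M_{1}$ in place of $M_{0}$.
\end{rem}

\section{Realization of Lie algebras}

In this section we use Corollary \ref{gad} to impose exponential equations on the automorphism group of a product of projective spaces.
We then let the resulting manifold vary by blowing up a moving point.

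\subsection{Equivariant blow-ups}
We use canonical principalization of ideals in the following form.

\begin{thm}[{\cite[Theorem 1.10 and Section 13]{BM}, \cite{Wl}}]\label{prin}
Let $X$ be a compact complex manifold and $\mathcal I\subset \mathcal O_{X}$ a non-zero coherent ideal.
There is a finite sequence $X_{k}\to\dots\to X_{0}=X$ of blow-ups, along smooth centers lying over the zero set of $\mathcal I$, such that $\mathcal I\cdot\mathcal O_{X_{k}}$ is invertible and every automorphism of $X$ preserving $\mathcal I$ lifts to each $X_{i}$ and preserves each center.
\end{thm}

\begin{prop}{\rm (cf. \cite{Br})}\label{blow}
Let $X$ be a compact complex manifold and $Z\subset X$ a closed analytic subset of codimension at least $2$.
There is a composition $\pi:\widetilde X\to X$ of blow-ups along smooth centers, which is an isomorphism over $X-Z$ and induces isomorphisms
\[\Aut^{0}(\widetilde X)\cong \Aut^{0}(X,Z),\qquad \pi_{1}(\widetilde X)\cong\pi_{1}(X).
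\]
If $Z$ is finite, we can take $\pi$ to be the blow-up of $Z$.
\end{prop}
\begin{proof}
Let $\pi$ be given by Theorem \ref{prin} for the ideal of $Z$.
If $Z$ is finite, the blow-up of $Z$ already has the properties listed in that theorem.
A blow-up along a smooth center does not change the fundamental group.

Take a holomorphic vector field on $X$ whose flow preserves $Z$.
Its flow preserves the first center, so the vector field is tangent to this center and lifts to $X_{1}$.
The lifted flow preserves the second center, and by induction the vector field lifts to $\widetilde X$.

Conversely, a holomorphic vector field on $\widetilde X$ gives one on $X-Z$, which extends to $X$ by Hartogs' theorem.
The two flows are intertwined by $\pi$.
Since $\pi^{-1}(Z)$ has pure codimension $1$ and $Z$ has codimension at least $2$, the set $Z$ consists exactly of the points having no neighborhood over which $\pi$ is an isomorphism.
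Hence the flow on $X$ preserves $Z$.

Connected Lie groups are generated by one-parameter subgroups.
Thus descent along $\pi$ is a surjective homomorphism $\Aut^{0}(\widetilde X)\to\Aut^{0}(X,Z)$, compatible through the exponential maps with a complex linear isomorphism of the Lie algebras.
It is injective, because $\pi$ is an isomorphism on a dense open set.
\end{proof}

Let $\widehat M$ be the blow-up of $M$ at $p_{0}$ and $p_{1}$.
It is simply connected, and $\Aut^{0}(\widehat M)=\C$ by Corollary \ref{gad} and Proposition \ref{blow}.
In the exceptional divisor $\PP(T_{p_{0}}M)$, consider
\[D=\{u_{3}=0\}\cong\PP^{2},\qquad d=[1:1:0:0]\in D,\qquad o=[0:0:0:1]\notin D.
\]
The algebraic group $\C^{\ast}\times \C$ acts on $D$ by
\[(a,b)\cdot[u_{0}:u_{1}:u_{2}]=[u_{0}:au_{1}:a(u_{2}+bu_{1})].
\]
The orbit map $(a,b)\mapsto (a,b)\cdot d=[1:a:ab]$ is an isomorphism onto the Zariski open set $\{u_{0}u_{1}\neq 0\}$.
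By \eqref{iso}, every $t\in \Aut^{0}(\widehat M)$ fixes $o$, preserves $D$, and acts on $D$ as the element $(e^{t},t)$.

\subsection{Exponential equations for linear groups}

\begin{prop}\label{expo}
Let $G$ be a connected linear complex Lie group and $V$ a representation of $G$.
There are a representation $W$ of $G$ containing $V$, a connected algebraic subgroup $H\subset GL(W)$, an integer $r\ge 1$, and algebraic homomorphisms $\chi_{j}:H\to \C^{\ast}$ and $\lambda_{j}:H\to\C$ $(1\le j\le r)$, such that $G\to GL(W)$ is an isomorphism onto the identity component of
\[\{h\in H\mid \chi_{j}(h)=e^{\lambda_{j}(h)},\ j=1,\dots,r\}.
\]
\end{prop}
\begin{proof}
Take a basis $\varphi_{1},\dots,\varphi_{k}$ of the space $\Hom(G,\C)$ of holomorphic homomorphisms.
Let $W$ be the direct sum of $V$, a non-zero faithful representation, and the representations
\[g\mapsto \begin{pmatrix}1&\varphi_{i}(g)\\ 0&1\end{pmatrix}\qquad (1\le i\le k).
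\]
We regard $G$ as a connected Lie subgroup of $GL(W)$ with Lie algebra $\g$, and we let $H$ be its Zariski closure.
By the choice of $W$, every element of $\Hom(G,\C)$ extends to an algebraic homomorphism $H\to \C$.

By (A1) and (A2), we have $[H,H]\subset G$ and $H/[H,H]=\C^{p}\times T$.
Denote by $\ft$ the Lie algebra of $T$ and by $\Lambda\subset \ft$ the kernel of its exponential map.
Put $\fb=\g/[\g,\g]\subset \C^{p}\oplus\ft$.
Since $G$ is Zariski dense in $H$, the projection $\fb\to\C^{p}$ is surjective.

The connected commutative Lie group $G/[H,H]$ injects into $\C^{p}\times T$, and so it is $\fb/(\fb\cap\Lambda)$.
Let $\fs$ be the complex span of $\fb\cap \Lambda$.
Then $\Hom(G,\C)=(\fb/\fs)^{\ast}$, and $\fs$ is the Lie algebra of an algebraic subtorus $S\subset T$.
Algebraic homomorphisms $T\to\C$ are trivial.
Hence every element of $(\fb/\fs)^{\ast}$ vanishes on $\fb\cap\ft$, that is, $\fb\cap\ft=\fs$.
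It follows that $\fb/\fs\subset \C^{p}\oplus \ft/\fs$ is the graph of a linear map $\ell:\C^{p}\to\ft/\fs$.

Identify $T/S$ with $(\C^{\ast})^{r}$, and accordingly $\ft/\fs$ with $\C^{r}$.
Let $\chi_{j}$ be the components of $H\to T\to T/S$, and let $\lambda_{j}$ be the components of the composition of $H\to\C^{p}$ with $\ell$.
The closed subgroup of $H$ defined by the equations $\chi_{j}=e^{\lambda_{j}}$ has Lie algebra $\bigcap_{j}\ker(d\chi_{j}-d\lambda_{j})=\g$.
Thus its identity component is $G$.
If $r=0$, we add the trivial equation given by $\chi_{1}=1$ and $\lambda_{1}=0$.
\end{proof}

Associated with these data, we have the connected algebraic subgroup
\begin{equation}\label{graph}
\Gamma=\left\{\left(h,(\chi_{j}(h),\lambda_{j}(h))_{1\le j\le r}\right)\mid h\in H\right\}\subset GL(W)\times (\C^{\ast}\times \C)^{r}.
\end{equation}
By Proposition \ref{expo}, the projection to $GL(W)$ identifies the identity component of
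\begin{equation}\label{int}
\left\{(g,t)\in GL(W)\times\C^{r}\mid \left(g,(e^{t_{j}},t_{j})_{1\le j\le r}\right)\in\Gamma\right\}
\end{equation}
with $G$.

\subsection{Realization of linear groups}

\begin{thm}\label{real}
Let $G$ be a connected linear complex Lie group and $V\neq 0$ a representation of $G$.
There are a simply connected compact complex manifold $X$, an isomorphism $G\cong\Aut^{0}(X)$ of complex Lie groups, and a $G$-equivariant holomorphic embedding $\PP(V)\to X$.
\end{thm}
\begin{proof}
Take $W$, $r$ and $\Gamma$ as above, and put $m=\dim W$ and $P=\PP(W\oplus\C)$.
We regard $GL(W)$ as an algebraic subgroup of $\Aut(P)=PGL_{m+1}$.
It fixes the point $x_{0}=\PP(0\oplus\C)$.
The manifold
\[X'=P^{m+2}\times\widehat M^{r}
\]
is compact and simply connected, and $\Aut^{0}(X')=(PGL_{m+1})^{m+2}\times\C^{r}$.

The algebraic group $L=PGL_{m+1}\times (\C^{\ast}\times\C)^{r}$ acts on the projective submanifold $Y=P^{m+2}\times D^{r}$ of $X'$, the first factor acting diagonally on $P^{m+2}$.
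Choose a projective frame $y\in P^{m+2}$, that is, $m+2$ points in general position, and put $\omega=(y,d,\dots,d)\in Y$.
The orbit map of $\omega$ is an isomorphism of $L$ onto a Zariski open set $O\subset Y$.
Let $\Delta=\{(x,\dots,x)\mid x\in P\}\subset P^{m+2}$, and define
\[Z_{1}=\Delta\times\widehat M^{r},\qquad Z_{2}=\overline{\Gamma\cdot\omega}\subset Y,\qquad Z=Z_{1}\cup Z_{2},
\]
where the bar denotes the Zariski closure in $Y$.
Since $\Gamma$ is Zariski closed in $L$, we have $Z_{2}\cap O=\Gamma\cdot\omega$.
An element of $L$ preserving $Z_{2}$ therefore sends $\omega$ into $\Gamma\cdot\omega$, and so it lies in $\Gamma$.
Thus the stabilizer of $Z_{2}$ in $L$ is exactly $\Gamma$.

The sets $Z_{1}$ and $Z_{2}$ are irreducible analytic subsets of $X'$.
The first has codimension $m(m+1)\ge 2$ and the second has codimension at least $2r\ge 2$.
Neither contains the other, since $y\notin\Delta$ and $D\neq\widehat M$.
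Hence $\Aut^{0}(X',Z)$ is the identity component of the group of elements
\[(g_{1},\dots,g_{m+2},t)\in (PGL_{m+1})^{m+2}\times\C^{r}
\]
preserving both $Z_{1}$ and $Z_{2}$.
Such an element preserves $Z_{1}$ if and only if all $g_{i}$ are equal to one element $g$.
In this case it preserves $Y$ and acts on $Y$ as $\left(g,(e^{t_{j}},t_{j})_{j}\right)\in L$.
So it preserves $Z_{2}$ if and only if $(g,t)$ belongs to the group \eqref{int}.
Thus $\Aut^{0}(X',Z)\cong G$.

Let $X\to X'$ be given by Proposition \ref{blow} for $Z$.
Then $X$ is simply connected and $\Aut^{0}(X)\cong G$.
Finally, the embedding
\[\PP(V)\ni x\mapsto (x,x_{0},\dots,x_{0},o,\dots,o)\in P^{m+2}\times\widehat M^{r}
\]
is $G$-equivariant.
Its image misses $Z_{1}$ because $x_{0}\notin\PP(V)$, and it misses $Z_{2}$ because $o\notin D$.
Hence it lifts to a $G$-equivariant embedding into $X$.
\end{proof}

\begin{cor}
Every finite-dimensional complex Lie algebra is isomorphic to $H^{0}(X,TX)$ for some simply connected compact complex manifold $X$.
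\end{cor}

\begin{ex}\label{ex1}
Consider the Lie algebra $\fr_{\alpha}$ of the introduction.
Let $\mathrm{Aff}$ be the group of affine transformations $u\mapsto au+b$ of $\C$, and take $H=\mathrm{Aff}\times \mathrm{Aff}\times\C$ with coordinates $(a_{1},b_{1},a_{2},b_{2},t)$.
The equations $a_{1}=e^{t}$ and $a_{2}=e^{\alpha t}$ define a subgroup with Lie algebra $\fr_{\alpha}$.
Thus two copies of $\widehat M$ suffice to realize it.

The image of $\fr_{\alpha}$ in $\gl([\fr_{\alpha},\fr_{\alpha}])$ is spanned by the diagonal matrix with entries $1$ and $\alpha$, if $\alpha\neq 0$.
For $\alpha\notin\Q$ this is not the Lie algebra of an algebraic subgroup, and so $\fr_{\alpha}$ is not the Lie algebra of any linear algebraic group.
By \cite{Fu, Li}, it is then not realized by any simply connected compact K\"ahler manifold.
\end{ex}

\subsection{Realization by small deformations}
For a representation $V$ of a Lie algebra $\g$ and $v\in V$, we denote the isotropy algebra by $\g_{v}=\{x\in\g\mid xv=0\}$.

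\begin{prop}\label{isot}
For each $n\ge 1$ there are a connected linear complex Lie group $G$, with Lie algebra $\g$, and a representation $V$ of $G$, such that every Lie algebra of dimension at most $n$ is isomorphic to $\g_{v}$ for some $v\in V$.
\end{prop}
\begin{proof}
We first find countably many representations which together give all Lie algebras.
For $m,r\ge 1$, put
\[L_{m,r}=GL_{m}\times(\C^{\ast}\times\C)^{r},\qquad G_{m,r}=GL_{m}\times\C^{r},
\]
and embed $G_{m,r}$ in $L_{m,r}$ by $t_{j}\mapsto (e^{t_{j}},t_{j})$.
Write $\C[L_{m,r}]$ as the union of an increasing sequence of finite-dimensional subspaces $R_{m,r,l}$ $(l\ge 1)$ which are stable under right translations.
Consider the countably many pairs
\[\left(G_{m,r}\times\C^{\ast},\ {\textstyle\bigwedge^{k}}R_{m,r,l}\right),\qquad 0\le k\le \dim R_{m,r,l},
\]
where $\C^{\ast}$ acts by scalars, and enumerate them as $(G_{i},V_{i})$.
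Each $G_{i}$ is connected and linear, and we denote its Lie algebra by $\g_{i}$.

By Ado's theorem and \eqref{int}, any Lie algebra is the Lie algebra of $G_{m,r}\cap\Gamma$ for some $m$ and $r$, with $\Gamma\subset L_{m,r}$ as in \eqref{graph}.
By (A3), $G_{m,r}\cap\Gamma$ is the stabilizer in $G_{m,r}$ of a line $\C v$ in some $\bigwedge^{k}R_{m,r,l}$.
The stabilizer of the vector $v$ in $G_{m,r}\times\C^{\ast}$ projects isomorphically onto it.
Thus every Lie algebra is isomorphic to $(\g_{i})_{v}$ for some $i$ and some $v\in V_{i}$.

We next show that finitely many indices $i$ suffice for the Lie algebras of a given dimension $\nu$.
Let $\mathcal L$ be the affine algebraic set of Lie brackets on $\C^{\nu}$.
Let $S_{i}\subset\mathcal L$ be the set of brackets isomorphic to $(\g_{i})_{v}$ for some $v\in V_{i}$.
It is the projection to $\mathcal L$ of the set of triples
\[(\mu,v,\phi)\in\mathcal L\times V_{i}\times\Hom_{\C}(\C^{\nu},\g_{i})
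\]
satisfying the following conditions:
\begin{itemize}
\item $\phi$ is an injective Lie algebra homomorphism $(\C^{\nu},\mu)\to\g_{i}$,
\item $\phi(\C^{\nu})v=0$,
\item the linear map $\g_{i}\ni x\mapsto xv\in V_{i}$ has rank $\dim\g_{i}-\nu$.
\end{itemize}
These conditions define a constructible set, and so $S_{i}$ is constructible by Chevalley's theorem.
We have seen that $\mathcal L=\bigcup_{i}S_{i}$.

A complex algebraic set covered by countably many constructible sets is covered by finitely many of them.
Indeed, by Baire's theorem, each irreducible component meets one of these sets in a Zariski dense subset, which then contains a non-empty Zariski open subset of the component.
The remaining points lie in an algebraic subset of smaller dimension, and we conclude by induction.
Hence there is a finite set $F$ of indices such that every Lie algebra of dimension at most $n$ is isomorphic to $(\g_{i})_{v}$ with $i\in F$ and $v\in V_{i}$.

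For $i\in F$, choose a faithful representation $W_{i}$ of $G_{i}$, and let $G_{i}$ act on $\End(W_{i})$ by left multiplication.
In $V_{i}\oplus\End(W_{i})$, the vector $(v,0)$ has isotropy algebra $(\g_{i})_{v}$, and the vector $(0,\mathrm{id})$ has isotropy algebra $0$.
Put
\[G=\prod_{i\in F}G_{i},\qquad V=\bigoplus_{i\in F}\left(V_{i}\oplus\End(W_{i})\right).
\]
The vector with component $(v,0)$ at the index $i$ and $(0,\mathrm{id})$ at all other indices has isotropy algebra $(\g_{i})_{v}$.
This proves the proposition.
\end{proof}

Combining this with Theorem \ref{real}, we obtain the main result.

\begin{thm}\label{univ}
For each $n\ge 1$ there is a proper holomorphic submersion $\mathcal X\to V$ onto a complex vector space, with simply connected fibers $X_{v}$, which has the following property.
For every complex Lie algebra $\mathfrak a$ of dimension at most $n$ and every neighborhood $U$ of $0$ in $V$, there is $v\in U$ such that
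\[H^{0}(X_{v},TX_{v})\cong\mathfrak a
\]
as Lie algebras.
\end{thm}
\begin{proof}
Take $G$ and $V$ as in Proposition \ref{isot}.
Apply Theorem \ref{real} to the representation $V\oplus\C$, where $G$ acts trivially on $\C$.
We obtain a simply connected compact complex manifold $X$, of dimension at least $2$, with $\Aut^{0}(X)=G$ and a $G$-equivariant injective holomorphic map
\[\iota:V\subset\PP(V\oplus\C)\to X.
\]
Let $\mathcal X$ be the blow-up of $X\times V$ along the graph of $\iota$.
Since this graph is a section of $X\times V\to V$, the map $\mathcal X\to V$ is a proper holomorphic submersion, and its fiber $X_{v}$ is the blow-up of $X$ at $\iota(v)$.
By Proposition \ref{blow}, $X_{v}$ is simply connected and $\Aut^{0}(X_{v})$ is the identity component of the stabilizer of $v$ in $G$.
Hence
\[H^{0}(X_{v},TX_{v})\cong\g_{v}.
\]
Choose $v$ with $\g_{v}\cong\mathfrak a$.
We have $\g_{\delta v}=\g_{v}$ for all $\delta\in\C^{\ast}$, and $\delta v\in U$ when $\delta$ is small.
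\end{proof}

\begin{cor}\label{pi}
Let $\Pi$ be a finitely presented group and $n\ge 1$.
There is a compact complex manifold with fundamental group $\Pi$ whose arbitrarily small deformations realize every complex Lie algebra of dimension at most $n$ as their Lie algebra of holomorphic vector fields.
In particular, all these Lie algebras are realized by complex structures on one closed smooth manifold with fundamental group $\Pi$.
\end{cor}
\begin{proof}
By Taubes \cite{Ta}, there is a compact complex threefold with fundamental group $\Pi$.
Its holomorphic vector fields form a finite-dimensional space, so there is a finite set on which no non-zero one vanishes identically.
The blow-up $X''$ of this set satisfies $H^{0}(X'',TX'')=0$ by Proposition \ref{blow}.
The family $X_{v}\times X''$ has the required property, and its members are diffeomorphic by Ehresmann's theorem.
\end{proof}

\begin{ex}\label{ex2}
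We return to Example \ref{ex1}.
Let $G$ be the universal covering group of $\mathrm{Aff}\times\mathrm{Aff}$, with coordinates $(t_{1},b_{1},t_{2},b_{2})$ such that $a_{j}=e^{t_{j}}$.
It is linear, being a subgroup of $\mathrm{Aff}\times\mathrm{Aff}\times\C^{2}$.
Let $G$ act on $V=\C^{3}$ by
\[(v_{1},v_{2},v_{3})\mapsto (v_{1},\ v_{2},\ v_{3}+t_{1}v_{1}+t_{2}v_{2}).
\]
For $\delta\neq 0$, the stabilizer of $v=\delta(\alpha,-1,0)$ is $\{t_{2}=\alpha t_{1}\}$, and its Lie algebra is $\fr_{\alpha}$.
The construction in the proof of Theorem \ref{univ} gives a family with $\Aut^{0}(X_{0})=G$ and $H^{0}(X_{v},TX_{v})\cong\fr_{\alpha}$ for these $v$.
Thus the Lie algebra of the central fiber is that of the algebraic group $\mathrm{Aff}\times\mathrm{Aff}$, while every $\fr_{\alpha}$, $\alpha\in\C$, occurs arbitrarily near to it.
\end{ex}

\begin{rem}
The finiteness argument in Proposition \ref{isot} gives no explicit bound for the dimension of $X_{v}$ in terms of $n$.
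At the level of groups, Theorem \ref{real} concerns only the identity component, and it does not treat non-linear groups.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Aka} K. Akao, On deformations of the Calabi-Eckmann manifolds. Proc. Japan Acad. {\bf 51} (1975), no. 6, 365--368.

\bibitem{BM} E. Bierstone, P. D. Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant. Invent. Math. {\bf 128} (1997), 207--302.

\bibitem{BoM} S. Bochner, D. Montgomery, Groups on analytic manifolds. Ann. of Math. (2) {\bf 48} (1947), 659--669.

\bibitem{Bo} A. Borel, Linear algebraic groups. Second edition. Graduate Texts in Mathematics, {\bf 126}. Springer-Verlag, New York, 1991.

\bibitem{Br} M. Brion, On automorphisms and endomorphisms of projective varieties. Automorphisms in birational and affine geometry, 59--81, Springer Proc. Math. Stat., {\bf 79}, Springer, Cham, 2014.

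\bibitem{CE} E. Calabi, B. Eckmann, A class of compact, complex manifolds which are not algebraic. Ann. of Math. (2) {\bf 58} (1953), 494--500.

\bibitem{Fu} A. Fujiki, On automorphism groups of compact K\"ahler manifolds. Invent. Math. {\bf 44} (1978), 225--258.

\bibitem{Ha} A. Haefliger, Deformations of transversely holomorphic flows on spheres and deformations of Hopf manifolds. Compositio Math. {\bf 55} (1985), no. 2, 241--251.

\bibitem{IK} H. Ishida, H. Kasuya, Non-invariant deformations of left-invariant complex structures on compact Lie groups. arXiv:2004.02523.

\bibitem{Li} D. I. Lieberman, Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds. Fonctions de plusieurs variables complexes III, 140--186, Lecture Notes in Math., {\bf 670}, Springer, Berlin, 1978.

\bibitem{LN} J. J. Loeb, M. Nicolau, Holomorphic flows and complex structures on products of odd-dimensional spheres. Math. Ann. {\bf 306} (1996), no. 4, 781--817.

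\bibitem{Se} J. Seade, Non-abelian LVM manifolds. arXiv:2610.25368.

\bibitem{Ta} C. H. Taubes, The existence of anti-self-dual conformal structures. J. Differential Geom. {\bf 36} (1992), 163--253.

\bibitem{Wa} H.-C. Wang, Complex parallisable manifolds. Proc. Amer. Math. Soc. {\bf 5} (1954), 771--776.

\bibitem{Wi} J. Winkelmann, Realizing connected Lie groups as automorphism groups of complex manifolds. Comment. Math. Helv. {\bf 79} (2004), 285--299.

\bibitem{Wl} J. W{\l}odarczyk, Resolution of singularities of analytic spaces. Proceedings of G\"okova Geometry-Topology Conference 2008, 31--63, G\"okova, 2009.
\end{thebibliography}
\end{document}
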